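\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bT}{{\mathbb{T}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\T}{{\mathcal{T}}}
\newcommand{\U}{{\mathcal{U}}}
\newcommand{\fD}{{\mathfrak{D}}}
\newcommand{\rC}{{\mathrm{C}}}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\ep}{\varepsilon}
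\newcommand{\ol}{\overline}
\newcommand{\Prim}{\operatorname{Prim}}

\begin{document}

\title[Cartan subalgebras]{Cartan subalgebras of $\cO_\infty$-stable C*-algebras and of $k$-graph C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a separable, nuclear, stable, $\cO_\infty$-stable C*-algebra has a C*-diagonal if and only if all of its ideals satisfy the UCT. The construction also shows that every second countable, locally compact, sober space is the primitive ideal space of a separable nuclear C*-algebra. We deduce that every $k$-graph C*-algebra acquires a C*-diagonal after tensoring with $\cO_\infty\otimes\K$. In contrast, we give a finite $2$-graph whose C*-algebra has no Cartan subalgebra, even up to Morita equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a row-finite, source-free $k$-graph \cite{KP00}. When $\Lambda$ is aperiodic, the canonical abelian subalgebra $\fD_\Lambda$ of $\ca(\Lambda)$ is Cartan in the sense of Renault \cite{Ren08}. For periodic graphs, Brown-Nagy-Reznikoff \cite{BNR14} replaced $\fD_\Lambda$ by the \textit{cycline subalgebra} $\M_\Lambda$. Yang \cite{Yan16} proved that $\M_\Lambda$ is always maximal abelian, and that it is Cartan when its bimodule spectrum is closed. It is always Cartan for $k=1$ \cite{NR12}, but not for $k=2$ \cite{BNRSW16, BLY16}. This does not rule out other Cartan subalgebras, and for certain self-similar graphs a different candidate does work \cite{ADHMNY26}.

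The general existence problem is well understood for simple classifiable C*-algebras. They have Cartan subalgebras \cite{LR19, Li20}, and Evington-Sibbel \cite{ES26a, ES26b} recently showed that they have \textit{C*-diagonals}, that is, Cartan subalgebras coming from principal groupoids. Conversely, a separable nuclear C*-algebra with a Cartan subalgebra satisfies the UCT, by Barlak-Li \cite{BL17}. The C*-algebra of a periodic $k$-graph, however, is never simple. The classification theorem that allows arbitrary ideal structure is Kirchberg's \cite{Kir00, Gab24}, which covers all separable, nuclear, stable, $\cO_\infty$-stable C*-algebras. To build models for these, one must realize both a primitive ideal space and an ideal-related $KK$-class. So we are led to three questions.
\begin{itemize}
\item[Q1.] \textit{Which algebras in Kirchberg's class have a C*-diagonal?}
\item[Q2.] \textit{Which spaces are primitive ideal spaces of separable nuclear C*-algebras?}
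\item[Q3.] \textit{Does every $\ca(\Lambda)$ have a Cartan subalgebra, at least up to Morita equivalence?}
\end{itemize}
In Q2 the space must be second countable, locally compact and sober. Whether this suffices is a question of Kirchberg (see \cite{Kir06, HK05}). It does if there is a basis of compact open sets \cite{BE78}, and Harnisch-Kirchberg \cite{HK05} reduced the general case to finding a suitable locally compact Hausdorff cover.

We answer all three questions.
\begin{itemize}
\item[(a)] For separable nuclear $A$, the algebra $A\otimes\cO_\infty\otimes\K$ has a C*-diagonal if and only if every ideal of $A$ satisfies the UCT (Theorem \ref{T:main}). In particular, $A\otimes\cO_2\otimes\K$ always has one.
\item[(b)] Every second countable, locally compact, sober space is the primitive ideal space of a separable nuclear C*-algebra with a C*-diagonal (Theorem \ref{T:prim}).
\item[(c)] $\ca(\Lambda)\otimes\cO_\infty\otimes\K$ always has a C*-diagonal (Theorem \ref{T:kgraph}), but Q3 has a negative answer for a $2$-graph with three vertices (Theorem \ref{T:no}).
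\end{itemize}

The paper is arranged as follows. Section \ref{S:Pre} lists the results that we quote. In Section \ref{S:CT} we use Snaith's theorem \cite{Sna81} to represent ideal-related $K$-theory by a continuous-trace algebra. In Section \ref{S:Y} we enlarge the spectrum of that algebra until it carries many local self-maps. Section \ref{S:Diag} uses these maps as the edges of a Toeplitz-Pimsner algebra, and answers Q1 and Q2. Two ideas there are borrowed: prescribing ideals through a Toeplitz-Pimsner algebra comes from \cite{HK05}, and removing isotropy with the point-like spaces of \cite{DPS18} comes from \cite{ES26a}. Section \ref{S:kgraph} answers Q3.

\section{Preliminaries}
\label{S:Pre}

\subsection{Cartan subalgebras and diagonals}

Let $D$ be an abelian C*-subalgebra of $A$ containing an approximate unit of $A$. A \textit{normalizer} is an element $a$ with $aDa^*\cup a^*Da\subseteq D$. One calls $D$ a \textit{C*-diagonal} if there is a faithful conditional expectation $A\to D$ whose kernel is the closed span of normalizers of square zero \cite{Kum86}. Separable Cartan pairs are exactly the pairs $(\ca_r(G,\Sigma),\rC_0(G^{(0)}))$, where $\Sigma$ is a twist over an effective, second countable, Hausdorff \'etale groupoid $G$. Diagonals correspond to principal $G$ \cite{Kum86, Ren08}. In particular, a minimal tensor product of diagonals is a diagonal. A Cartan subalgebra has nonzero intersection with every nonzero ideal.

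\subsection{Primitive ideal spaces}

A $T_0$ space is \textit{sober} if every irreducible closed set is the closure of a point. It is \textit{locally compact} if every point has a base of compact neighbourhoods; no Hausdorff condition is implied. Following Kirchberg, we call a second countable, locally compact, sober space a \textit{Dini space}. The primitive ideal space of a separable C*-algebra is a Dini space, and a sober space is determined by its lattice of open sets.

Let $X$ be a Dini space. For open sets, write $V\Subset U$ if there is a compact set $K$ with $V\subseteq K\subseteq U$. In that case $V\Subset W\Subset U$ for some $W$. By \cite[Theorem 44]{dB13}, $X$ has a \textit{complete quasi-metric}. This is a function $\delta:X\times X\to[0,\infty)$, vanishing on the diagonal and satisfying the triangle inequality, with the following properties.
\begin{itemize}
\item The balls $N(x,\ep)=\{x':\delta(x,x')<\ep\}$ form a base of open neighbourhoods of $x$.
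\item If $\sup_{m\ge n}\delta(x_n,x_m)\to0$, then there is a unique $x$ with $\delta(x,x_n)\to0$ and $\delta(x_n,x)\to0$. We call $x$ the \textit{limit} of $(x_n)$.
\end{itemize}
Thus $\delta(x,x')=0$ if and only if every open set containing $x$ contains $x'$. If $V\Subset U$, compactness gives $\ep>0$ such that $N(x,\ep)\subseteq U$ for all $x\in V$.

\subsection{C*-algebras over a space}

A \textit{C*-algebra over $X$} is a C*-algebra $A$ with a continuous map $\Prim A\to X$. Each open $U\subseteq X$ then determines an ideal $A(U)$. We call $A$ \textit{tight} if the map is a homeomorphism. Put $S^mA=\rC_0(\bR^m)\otimes A$. The group $E(X;B,A)$ of Dadarlat-Meyer \cite{DM12} consists of the homotopy classes of asymptotic morphisms $SB\otimes\K\to SA\otimes\K$ that asymptotically map $SB(U)\otimes\K$ into $SA(U)\otimes\K$ for every $U$. It is stable, Bott periodic and half exact in each variable.

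\begin{thm}
\label{T:quoted}
Let $A$ and $B$ be separable C*-algebras over a Dini space $X$.
\begin{itemize}
\item[(i)] \cite[Theorem 3.10]{DM12} An element of $E(X;B,A)$ is invertible if its image in $E(B(U),A(U))$ is invertible for every open $U$.
\item[(ii)] If $A$ and $B$ are nuclear, tight and $E(X)$-equivalent, then $A\otimes\cO_\infty\otimes\K\cong B\otimes\cO_\infty\otimes\K$.
\end{itemize}
\end{thm}

Part (ii) is Kirchberg's classification by $KK(X)$ \cite{Kir00, Gab24}, combined with Gabe's theorem that $E(X)$ and $KK(X)$ agree on such algebras \cite{Gab22}.

\smallskip
\noindent\textbf{Conventions.} C*-algebras are separable, apart from multiplier algebras and the like. Ideals are closed and two-sided. All $k$-graphs are row-finite and source-free. The letter $X$ denotes a Dini space with a fixed complete quasi-metric $\delta$.

\section{Ideal-related $K$-theory has continuous-trace models}
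\label{S:CT}

Fix a C*-algebra $A$ over $X$. We shall build a continuous-trace algebra over $X$ with the same $K$-theory on every open set. It will be assembled from mapping cones and inductive limits, and four lemmas prepare for this.

\begin{defn}
A $*$-homomorphism $\alpha:C\to D$ has \textit{rank one} if, for every irreducible representation $\sigma$ of $D$, the representation $\sigma\alpha$ is either zero or irreducible on its essential subspace.
\end{defn}

Compositions of such maps have rank one, as do tensor products of such maps between type I algebras. The cone of $\alpha$ is
\[
C_\alpha=\{(c,f)\in C\oplus \rC_0([0,1),D):f(0)=\alpha(c)\}.
\]

\begin{lem}
\label{L:CT}
Cones and sequential inductive limits of rank-one maps between continuous-trace algebras have continuous trace. The canonical maps into such a limit have rank one.
\end{lem}

\begin{proof}
A positive element $a\in C$ is \textit{abelian} if $aCa$ is commutative, or equivalently if $a$ has rank at most one in every irreducible representation. An algebra has continuous trace exactly when its spectrum is Hausdorff and it is generated as an ideal by abelian elements.

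If $c$ is abelian, so is $(c,f\alpha(c))\in C_\alpha$ for every scalar function $f\ge0$ with $f(0)=1$. If $c,c'$ lie in orthogonal ideals, no irreducible representation of $C_\alpha$ is nonzero on both lifts. This separates the points of $\widehat C$ from each other. Taking $f$ with small support separates them from the points of $(0,1)\times\widehat D$. So $C_\alpha$ has continuous trace.

Let $B=\varinjlim B_n$. The connecting maps preserve abelian elements, and hence so do the maps $\iota_n:B_n\to B$. Thus abelian elements generate $B$. Let $\sigma$ be irreducible on $B$. The sum of two abelian elements from orthogonal ideals of $B_n$ is abelian. So $\sigma\iota_n$ is supported on at most one point of $\widehat B_n$, with multiplicity one, and $\iota_n$ has rank one. Two distinct points of $\widehat B$ restrict to distinct points of $\widehat B_n$ for large $n$, and orthogonal ideals of $B_n$ then separate them.
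\end{proof}

Fix a countable basis $\U$ of $X$ that contains $X$ and is closed under finite unions and intersections. A \textit{filtered algebra} is a continuous-trace algebra $C$ with an increasing family of ideals $(C(U))_{U\in\U}$. A \textit{map} of filtered algebras is a rank-one homomorphism taking each $C(U)$ into $D(U)$. A homotopy is a map into $\rC([0,1],D)$. Let $[C,D]$ be the set of homotopy classes of maps $C\to D\otimes\K$, and put
\[
\{C,D\}_j=\varinjlim_m\,[S^mC,S^{m+j}D].
\]
As in the Spanier-Whitehead category, concatenation of paths makes these abelian groups. They have composition products, defined using $\K\otimes\K\cong\K$. Tensor products make them modules over the ring $R_*=\{\bC,\bC\}_*$, formed without filtrations.

A nonzero rank-one homomorphism $\rC_0(\bR^m)\to\K$ has the form $f\mapsto f(x)e$, with $x\in\bR^m$ and $e$ a rank-one projection. Together with $0$, these form a space weakly equivalent to $\mathbb S^m\wedge\bC P^\infty_+$. Hence $R_*=\pi_*^s(\bC P^\infty_+)$, with the product given by tensoring lines. Passing to $K$-theory gives the ring homomorphism $R_*\to\pi_*KU$ defined by the tautological line bundle. Snaith's theorem \cite{Sna81} says that there is $\beta\in R_2$, mapping to the Bott element, such that
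\begin{equation}
\label{E:Snaith}
R_*[\beta^{-1}]\longrightarrow\pi_*KU\quad\text{is an isomorphism.}
\end{equation}
We therefore define
\[
h(C,D)=\varinjlim\big(\{C,D\}_0\xrightarrow{\ \beta\ }\{C,D\}_2\xrightarrow{\ \beta\ }\cdots\big).
\]
These are the morphisms of a category in which $\beta$ identifies $C$ with $S^2C$. Since $\beta$ is invertible in $E$-theory, every $h$-morphism has an $E$-theory class.

\begin{lem}
\label{L:Puppe}
For a map $\alpha:C\to D$ and a filtered algebra $F$, both $h(F,\cdot)$ and $h(\cdot,F)$ turn $SC\to SD\to C_\alpha\to C\to D$ into exact sequences.
\end{lem}

\begin{proof}
The usual Puppe argument applies. A map into $C_\alpha$ is a map $g$ into $C$ together with a null-homotopy of $\alpha g$. This gives covariant exactness at $C$. The cone $C_p$ of the projection $p:C_\alpha\to C$ is homotopy equivalent to $SD$. So any three consecutive terms form a cone sequence, up to homotopy and sign. If $g:C\to F\otimes\K$ and $gp$ is null-homotopic, then $g$ and the null-homotopy define a map $C_p\to SF\otimes\K$, which factors $\pm Sg$ through $S\alpha$. This gives contravariant exactness at $C$ after suspension.

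Every homomorphism and homotopy used here is obtained from the given ones by reparametrizing and concatenating paths. So all of them are filtered and of rank one. Finally, direct limits preserve exactness.
\end{proof}

For nonempty $U\in\U$, let $\bC_U$ be $\bC$ with $\bC_U(V)=\bC$ if $U\subseteq V$, and $\bC_U(V)=0$ otherwise. The \textit{finite complexes} are the filtered algebras obtained from $0$ by repeatedly suspending, tensoring with $\K$, and passing from $D$ to the cone of a map $S^m\bC_U\to D$. The last operation adds a \textit{cell} $\bR^m$ to the spectrum, and we give its points the \textit{label} $U$. Other points inherit their labels. Then $D(V)$ is the ideal corresponding to the points whose labels are contained in $V$.

A \textit{down-set} is a subset $\Gamma\subseteq\U$ closed under passing to smaller members of $\U$. Put $D(\Gamma)=\sum_{V\in\Gamma}D(V)$. This is again a finite complex, made of the cells with labels in $\Gamma$. By \eqref{E:Snaith}, Lemma \ref{L:Puppe} and the five lemma, induction on the number of cells gives
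\begin{equation}
\label{E:hK}
h(S^m\bC,D(\Gamma))\cong K_m(D(\Gamma))\qquad\text{(without filtrations)}.
\end{equation}

Suppose that the labels of a finite complex $D$ lie in a finite set $\cL\subseteq\U$ that contains $X$ and is closed under intersections. Give $\cL$ the topology whose open sets are its downward closed subsets. The labels make $D$ a C*-algebra over $\cL$. The map $x\mapsto\min\{U\in\cL:x\in U\}$ does the same for $A$. An asymptotic morphism is $\cL$-equivariant exactly when it asymptotically takes $D(U)$ into $A(U)$ for every label $U$. Hence
\[
\E(D):=E(\cL;D,A)
\]
does not depend on $\cL$. It is a contravariant functor for $h$-morphisms, it is exact on cone sequences, and $\E(S^m\bC_U)=K_m(A(U))$.

\begin{lem}
\label{L:cell}
There are finite complexes $D_k$, $h$-morphisms $D_k\to D_{k+1}$ and compatible classes $\phi_k\in\E(D_k)$ which induce isomorphisms
\[
\varinjlim_k K_*(D_k(\Gamma))\cong K_*\big(A(\textstyle\bigcup\Gamma)\big)\quad\text{for all down-sets }\Gamma.
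\]
\end{lem}

\begin{proof}
Let $\phi\in\E(D)$, and let $\xi\in K_*(D(U))$ satisfy $\phi_*\xi=0$ in $K_*(A(U))$. By \eqref{E:hK}, $\xi$ is represented by a map $\alpha:S^m\bC_U\to S^jD\otimes\K$. After suspending we may take $j$ odd. By exactness, $\phi$ extends along the $h$-morphism $D\cong S^{j+1}D\otimes\K\to C_\alpha$, and this morphism kills $\xi$. Taking $\alpha=0$ instead, we can extend $\phi$ so that its range contains a prescribed element of $K_*(A(U))$. Start from $D_1=0$. Only countably many such tasks arise, so we can arrange that $\varinjlim K_*(D_k(U))\cong K_*(A(U))$ for all $U\in\U$.

This proves the claim for down-sets with one generator. Intersecting the down-set generated by $V_1,\dots,V_n$ with that generated by $V$ gives the down-set generated by the $V_i\cap V$. So Mayer-Vietoris and induction give the claim for finitely generated down-sets. The general case follows from continuity of $K$-theory.
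\end{proof}

The labels so far are open sets, and we need points of $X$. To shrink them, let $\Gamma_n(U)$ be the set of those $V\in\U$ for which there are $x\in X$ and $0<\ep\le1/n$ with
\begin{equation}
\label{E:small}
V\subseteq N(x,\ep)\quad\text{and}\quad N(x,2\ep)\subseteq U.
\end{equation}
This is a down-set with union $U$, and it increases with $U$. For a finite complex $D$, let $D^{(n)}$ be $D$ with the smaller filtration $D^{(n)}(U)=D(\Gamma_n(U))$.

\begin{lem}
\label{L:lift}
For every finite complex $C$ and every $n$, composition with the $\phi_k$ gives a bijection $\varinjlim_k h(C,D_k^{(n)})\to\E(C)$.
\end{lem}

\begin{proof}
For $C=S^m\bC_U$, the left side is $\varinjlim_k K_m(D_k(\Gamma_n(U)))$ by \eqref{E:hK}, and Lemma \ref{L:cell} applies. Both sides are exact on cone sequences in $C$. Now use the five lemma and induction on the number of cells.
\end{proof}

\begin{thm}
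\label{T:CT}
For every C*-algebra $A$ over $X$, there are a continuous-trace algebra $B$ over $X$ and a class $\phi\in E(X;B,A)$ inducing isomorphisms $K_*(B(U))\cong K_*(A(U))$ for all open $U\subseteq X$.
\end{thm}

\begin{proof}
Enumerate $\U$. By Lemma \ref{L:lift}, choose $k_1<k_2<\cdots$ and $\psi_n\in h(D_{k_n},D^{(n)}_{k_{n+1}})$ with $\phi_{k_{n+1}}\psi_n=\phi_{k_n}$. The groups $K_*(D_{k_n}(U))$ are finitely generated. So, by Lemma \ref{L:cell}, we may take $k_{n+1}$ so large that $\psi_n$ kills the kernel of $K_*(D_{k_n}(U))\to K_*(A(U))$ for the first $n$ members $U$ of $\U$. The direct limit of $K_*(D_{k_n}(U))$ along the $\psi_n$ is then $K_*(A(U))$.

Choose an even $a_1$ such that $\beta$ is represented by a map $S^{a_1}\bC\to S^{a_1+2}\bC\otimes\K$. Suppose that an even $a_n\ge a_1$ is given, and put $B_n=S^{a_n}D_{k_n}\otimes\K$. Represent $\psi_n$ by a map defined on $S^mD_{k_n}$, with $m\ge a_n$ even, and precede it by $(m-a_n)/2$ applications of $\beta$. This gives an even $a_{n+1}\ge a_n$ and an actual map $B_n\to B_{n+1}^{(n)}$ representing $\psi_n$. By Lemma \ref{L:CT}, $B=\varinjlim B_n$ has continuous trace.

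A point $p\in\widehat B$ restricts to a point of $\widehat B_n$ for all large $n$. The labels $U_n$ of these points satisfy $U_{n+1}\in\Gamma_n(U_n)$. Let $x_n,\ep_n$ witness this as in \eqref{E:small}. For $m>n$ we have $x_m\in U_{n+1}\subseteq N(x_n,\ep_n)$. So $(x_n)$ has a limit $\pi(p)$, and $\delta(x_n,\pi(p))\le\ep_n$. Hence $\pi(p)\in U_n$. Since $\delta(\pi(p),x_n)\to0$, the $U_n$ form a neighbourhood base at $\pi(p)$. For $U\in\U$, it follows that $\pi^{-1}(U)$ is the spectrum of the ideal $\varinjlim B_n(U)$. Thus $\pi:\widehat B\to X$ is continuous and $B(U)=\varinjlim B_n(U)$.

It remains to assemble the classes $\phi_{k_n}\in\E(B_n)$, which we do by the homotopy limit argument of \cite{Dad94}. Represent them by asymptotic morphisms on $SB_n$. Join the $n$-th to the restriction of the next by an equivariant homotopy parametrized by $s\in[n,n+1]$. For $b\in SB_n$, the homotopies patch to a bounded continuous function
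\[
F_b:[n,\infty)\times[0,\infty)\to SA\otimes\K .
\]
As $t\to\infty$, locally uniformly in $s$, the assignment $b\mapsto F_b(s,t)$ is asymptotically a contractive equivariant $*$-homomorphism, compatible with the connecting maps. Restrict to compatible countable dense $\mathbb Q[i]$-$*$-subalgebras that are dense in every $SB_n(U)$. Then there are only countably many conditions. Choose a continuous increasing $\tau\to\infty$ such that the first $m$ of them hold within $1/m$ whenever $s\le m+1$ and $t\ge\tau(m)$. Then $b\mapsto F_b(s,\tau(s))$, as $s\to\infty$, defines a class $\phi\in E(X;B,A)$. The homotopy $F_b((1-u)n+us,\tau(s))$, $0\le u\le1$, shows that $\phi$ restricts to $\phi_{k_n}$. So $\phi$ induces isomorphisms for $U\in\U$, and for all open $U$ by continuity.
\end{proof}

\section{Spectra can be given many local maps}
\label{S:Y}

The structure map of any space over $X$ is denoted by $\pi$. A continuous map $\lambda$ between spaces over $X$ is \textit{descending} if $\delta(\pi\lambda(w),\pi(w))=0$ for all $w$.

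\begin{defn}
A second countable, locally compact Hausdorff space $Y$ with a continuous map $\pi:Y\to X$ is \textit{rich} if the following hold.
\begin{itemize}
\item[(R1)] Distinct open subsets of $X$ have distinct preimages.
\item[(R2)] For every $y\in Y$ and every neighbourhood $V$ of $y$, there is an open $U\ni\pi(y)$ such that each point of $\pi^{-1}(U)$ has a neighbourhood admitting a descending map into $V$.
\end{itemize}
\end{defn}

Let $P$ be a second countable, locally compact Hausdorff space over $X$, possibly empty. Our aim is to embed $P\times(0,\infty)$ in a rich space without changing $K$-theory. The difficulty is that points added to secure (R2) have limits at which (R2) may fail again. We send the bad limits to infinity with a divergent series, in the manner of the Lelek fan and the complete Erd\H os space.

We first construct spaces $P=Z_1\subseteq Z_2\subseteq\cdots$ over $X$. The space $Z_{n+1}$ is the disjoint union of $Z_n$ and finitely many compact \textit{pieces}. A piece is either a \textit{dot}, that is, a copy of a point of $X$, or a copy of a compact subset of $P$. Each piece is \textit{attached} at a point of the one-point compactification $Z_n^+$. This means that the retraction $Z_{n+1}^+\to Z_n^+$ collapses the piece to that point. As we go, we choose metrics $d_n$ on $Z_n^+$ making the retractions contractive.

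Fix increasing compact sets $P_n$ whose interiors cover $P$, and list the pairs $V_j\Subset V_j'$ of members of $\U$. At the start of stage $n$ we have $Z_n$, a number $\ep_n>0$, and open sets $G_n(x)$ with $x\in G_n(x)\Subset N(x,\ep_n)$ for all $x\in X$. The initial $\ep_1$ and $G_1$ are arbitrary. Stage $n$ has five steps, and each finite choice is possible by compactness.
\begin{itemize}
\item[(1)] Choose a finite set $Q_n\subseteq Z_n$ containing all dots, with the following property. For each $w\in P_n\cup(Z_n\setminus P)$ there is $q\in Q_n$, in the same piece as $w$ (or in $P$ if $w\in P$), with $d_n(q,w)<1/n$ and $\pi(w)\in G_n(\pi q)$.
\item[(2)] For $q\in Q_n$, choose $G_n(\pi q)\Subset U_q\Subset U_q'\Subset N(\pi q,\ep_n)$. Choose $\ep_{n+1}\le\ep_n/2$ such that $N(x,3\ep_{n+1})\subseteq U_q'$ for all $q\in Q_n$ and $x\in U_q$. Then choose $G_{n+1}$.
\item[(3)] Choose a finite family $\cS_n$ of compact subsets of $P$, of $d_1$-diameter less than $1/n$, whose interiors cover $P_n$. Do this so that each $K\in\cS_n$ has a point $p_K$ with $\pi(K)\subseteq N(\pi p_K,\ep_{n+1})$.
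\item[(4)] At each $q\in Q_n$ attach two kinds of pieces. The \textit{inner} pieces are finitely many dots $x\in U_q$ whose sets $G_{n+1}(x)$ cover $G_n(\pi q)$, and a copy of each $K\in\cS_n$ with $\pi(p_K)\in G_n(\pi q)$. The \textit{outer} pieces are finitely many dots $x\in N(\pi q,\ep_n)$ whose sets $G_{n+1}(x)$ cover $U_q'$.
\item[(5)] For each $j\le n$, attach at $\infty$ finitely many dots $x\in V_j'$ whose sets $G_{n+1}(x)$ cover $V_j$.
\end{itemize}

Let $Z=(\varprojlim Z_n^+)\setminus\{\infty\}$, with projections $r_n:Z\to Z_n^+$. We identify $Z_n$ with the closed set of sequences that are constant from $n$ on. We say that $z$ \textit{enters} a piece attached at stage $n$ if $r_{n+1}z$ lies in it.

Every piece attached at $q\in Q_n$ lies over $N(\pi q,\ep_n)$. So the sequence $(\pi r_nz)$, which is defined for large $n$, has a limit $\pi(z)$. Whenever $r_nz\ne\infty$, we have
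\begin{equation}
\label{E:close}
\delta(\pi r_nz,\pi z)<2\ep_n,\qquad\text{and}\qquad\lim_m\delta(\pi z,\pi r_mz)=0.
\end{equation}
Hence $\delta(\pi z,\pi z')\le\delta(\pi z,\pi r_nz)+\delta(\pi r_nz,\pi r_nz')+2\ep_n$, which shows that $\pi:Z\to X$ is continuous.

A piece attached at stage $n$ has \textit{cost} $1/n$ if it is outer or is attached at a point of $P^+$. All other pieces have cost $0$. Let $c(z)\in[0,\infty]$ be the total cost of the pieces that $z$ enters. As a supremum of locally constant functions, $c$ is lower semicontinuous. Therefore
\[
Y=\{(z,s)\in Z\times(0,\infty):s\ge c(z)\}
\]
is closed in $Z\times(0,\infty)$, and so is locally compact. Put $\pi(z,s)=\pi(z)$.

A \textit{test set of index at least $m$} is a point of $X$, or a member of $\cS_j$ for some $j\ge m$. The first two lemmas find descending maps on test sets.

\begin{lem}
\label{L:dot}
Let $q$ be a dot of $Z_n$, and let $K$ be a test set of index at least $n$ with $\pi(K)\subseteq G_n(\pi q)$. Then there is a descending map $K\to r_n^{-1}(q)$ on whose range $c=c(q)$.
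\end{lem}

\begin{proof}
Let $x$ be $K$ itself if $K$ is a point of $X$, and let $x=\pi(p_K)$ otherwise. By (4) there are dots $q=q_n,q_{n+1},\dots$ with $x\in G_j(\pi q_j)$, where $q_{j+1}$ is an inner dot attached at $q_j$ at stage $j$. If $K\in\cS_j$, use the copy of $K$ attached at $q_j$. If $K$ is a point, use $z=(q_j)$. Indeed, $\delta(\pi z,x)\le\delta(\pi z,\pi q_j)+\ep_j\to0$.
\end{proof}

\begin{lem}
\label{L:host}
Let $V$ be a neighbourhood of $y\in Y$. There are an open $U\ni\pi(y)$ and an integer $m$ such that every test set of index at least $m$ lying over $U$ has a descending map into $V$.
\end{lem}

\begin{proof}
Write $y=(z,s)$. Since $c(z)<\infty$ and $\sum1/n=\infty$, there are infinitely many stages at which $z$ incurs no cost. Let $n$ be a large one, so that $w=r_nz$ lies in $P_n\cup(Z_n\setminus P)$. Either $z$ enters an inner piece at stage $n$, and we put $q=w$; or $r_{n+1}z=w$, and we take $q$ as in (1). In both cases $\pi r_{n+1}z\in N(x,\ep_{n+1})$ for some $x\in U_q$. By \eqref{E:close} and (2), $\pi(z)\in U_q'$. So some outer dot $q'$ attached at $q$ satisfies $\pi(z)\in U:=G_{n+1}(\pi q')$. Moreover,
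\[
c(q')=c(w)+1/n\le s+1/n.
\]
By Lemma \ref{L:dot}, every test set of index at least $n+1$ over $U$ has a descending map into $Y\cap(r_n^{-1}(q)\times\{s+1/n\})$. Since $d_n(q,r_nz)<1/n$, this set lies in $V$ when $n$ is large.
\end{proof}

We pass from test sets to neighbourhoods by successive approximation, as in Michael's selection theorems.

\begin{lem}
\label{L:rich}
The space $Y$ is rich.
\end{lem}

\begin{proof}
For (R1), let $x\in U\setminus U'$, and choose $j$ with $x\in V_j\Subset V_j'\Subset U$. For $n\ge j$, step (5) and Lemma \ref{L:dot} give a point $z$ of finite cost with $\pi r_{n+1}z\in V_j'$ and $\delta(\pi z,x)=0$. Then $\pi(z)\notin U'$. If $n$ is large, then $\pi(z)\in U$ by \eqref{E:close}.

For (R2), fix a metric on $Y$, with open balls $B(\cdot,\cdot)$. Choose $\eta>0$ such that the closed ball $C$ of radius $2\eta$ about $y$ is compact and contained in $V$. Let $U$ and $m_0$ be given by Lemma \ref{L:host} for $B(y,\eta)$. For each $k\ge1$ there are $\eta_k>0$ and $m_k$ with the following property.
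\begin{itemize}
\item[$(*)$] If $y'\in C$, then every test set of index at least $m_k$ lying over $N(\pi y',\eta_k)$ has a descending map into $B(y',2^{-k}\eta)$.
\end{itemize}
Indeed, Lemma \ref{L:host} and the triangle inequalities give such constants for all $y'$ near any given point, and $C$ is compact.

Let $z\in Z$ with $\pi(z)\in U$. We claim that, for arbitrarily large $n$, the point $r_nz$ has a compact neighbourhood $K_0$ in $Z_n$ with a descending map $\lambda:K_0\to B(y,\eta)$. If $z$ enters infinitely many pieces, take a piece entered at a late stage $n-1$; it lies over $U$ by \eqref{E:close}. If $z$ is a dot, take $K_0=\{z\}$. Otherwise $z$ lies in $P$ or in a copy of a compact subset of $P$. Intersect that set with a member of $\cS_n$ having the point in its interior; such a member lies over $U$ for large $n$. In each case the choice of $U$ and $m_0$ supplies $\lambda$.

Choose $n_1<n_2<\cdots$ with $n_k\ge m_k$ and $2\ep_{n_k}\le\eta_k$, where $n_1$ is as in the claim. Then $W=r_{n_1}^{-1}(K_0)$ is a neighbourhood of $z$, and $\lambda$ is defined on $W\cap Z_{n_1}$. Suppose that $\lambda$ has been extended to a descending map
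\[
W\cap Z_{n_k}\to B\big(y,(2-2^{1-k})\eta\big).
\]
The rest of $W\cap Z_{n_{k+1}}$ consists of finitely many pieces. The map $r_{n_k}$ collapses each such piece $K$ to a point $q\in W\cap Z_{n_k}$. By \eqref{E:close},
\[
\pi(K)\subseteq N(\pi q,\eta_k)\subseteq N(\pi\lambda(q),\eta_k).
\]
So $(*)$ extends $\lambda$ over $K$, with values in $B(\lambda(q),2^{-k}\eta)$.

The continuous maps $\lambda_k=\lambda\circ r_{n_k}$ therefore converge uniformly to a map $\lambda_\infty:W\to C$. For $w\in W$,
\[
\delta(\pi\lambda_\infty(w),\pi w)\le\delta(\pi\lambda_\infty(w),\pi\lambda_k(w))+2\ep_{n_k}\to0.
\]
So $\lambda_\infty$ is descending. Composing it with the projection $Y\to Z$ proves (R2).
\end{proof}

\begin{thm}
\label{T:rich}
Every continuous-trace algebra $B$ over $X$, including $B=0$, has its suspension $SB$ $E(X)$-equivalent to a continuous-trace algebra with rich spectrum.
\end{thm}

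\begin{proof}
Carry out the construction with $P=\widehat B$. The set $Z\setminus P$ is the disjoint union of the compact open sets $r_{n+1}^{-1}(K)$, where $K$ is attached at stage $n$ at a point of $P^+$. On such a set $c\ge1/n$. In particular $r_1^{-1}(P)$ is clopen in $Z$. Take the pullback of $B$ along $r_1$ over this set, and the trivial field $\bC$ over its complement. Pulling back further gives a continuous-trace algebra $B_Y$ with spectrum $Y$, which is an algebra over $X$ through $\pi$.

Since $c=0$ on $P$, restriction to $P\times(0,\infty)$ gives surjections $B_Y(U)\to SB(U)$. Each kernel is a direct sum indexed by the compact open sets above. On each summand $s$ is bounded away from $0$, so the translations $f(z,s)\mapsto f(z,s+t)$, $0\le t\le\infty$, contract it. Hence each of these surjections is an $E$-equivalence, and Theorem \ref{T:quoted}(i) applies.
\end{proof}

\section{When do $\cO_\infty$-stable algebras have diagonals}
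\label{S:Diag}

We now use the descending maps as edges of a graph.

\begin{prop}
\label{P:Toeplitz}
Every continuous-trace algebra $B$ over $X$ with rich spectrum $Y$ is $E(X)$-equivalent to a tight nuclear C*-algebra $\T$ with a C*-diagonal.
\end{prop}

\begin{proof}
Choose abelian elements $a_1,a_2,\dots$ generating $B$ as an ideal. Replace $B$ by the Morita equivalent algebra $\K(\bigoplus_i\ol{a_iB})$. Then there are orthogonal multiplier projections $p_i$, with strict sum $1$, such that $p_iBp_i=\rC_0(Y_i)$ for an open cover $(Y_i)$ of $Y$.

An \textit{edge} $e$ consists of indices $i,j$, an open set $W_e\subseteq Y_j$, and a descending map $\lambda_e:W_e\to Y_i$. It defines a $B$-correspondence
\[
H_e^0=Bp_i\otimes_{\rC_0(Y_i)}\rC_0(W_e)\otimes_{\rC_0(Y_j)}p_jB,
\]
where $\rC_0(Y_i)$ acts through $\lambda_e$. Fix a countable basis of $Y$ subordinate to $(Y_i)$. For each basic set $V$, choose countably many edges into $V$ whose domains cover the domains of all descending maps from open sets into $V$. Add the identity maps of the $Y_i$, and repeat every chosen edge infinitely often.

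By \cite{DPS18}, there is an infinite compact metric space $\Omega$ with the $K$-theory of a point and with a minimal homeomorphism $\rho$. Put $B'=B\otimes\rC(\Omega)$. Then $B\to B'$ is an $E(X)$-equivalence. Let $H_e=H_e^0\otimes\rC(\Omega)$, where $f\in\rC(\Omega)$ acts on the left as $f\circ\rho$. Write $\cH_v$ for the irreducible representation of $B'$ at $v\in Y\times\Omega$. Then
\begin{equation}
\label{E:fibre}
H_e\otimes_{B'}\cH_v\cong
\begin{cases}
\cH_{(\lambda_e\times\rho)(v)}&\text{if }v\in W_e\times\Omega,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Let $\T$ be the Toeplitz algebra of $H=\bigoplus_eH_e$. It is nuclear by \cite[Theorem 7.2]{Kat04}. The algebra $\rC(\Omega)$ acts on $\T$ by multipliers, and
\begin{equation}
\label{E:comm}
fa=a\,(f\circ\rho^m)\quad\text{if $a\in\T$ has gauge degree $m$.}
\end{equation}

\textit{Ideals.} Let $\Phi_m$ be the projection of $\T$ onto the elements of degree $m$. Since $\rho$ has no periodic points, \eqref{E:comm} shows that $\sum_lf_laf_l\to\Phi_0(a)$ along finer and finer partitions of unity $(f_l^2)$ on $\Omega$. So $\Phi_0$ preserves every ideal. As $\Phi_m(a)\Phi_m(a)^*=\Phi_0(a\Phi_m(a)^*)$, so does every $\Phi_m$. Thus all ideals of $\T$ are gauge invariant.

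By \cite[Theorem 8.6]{Kat07}, these ideals correspond to pairs of ideals $I\subseteq I'\subseteq J(I)$ of $B'$ with $IH\subseteq HI$. Here $I$ is the intersection with $B'$. The ideal $J(I)/I$ consists of the elements of $B'/I$ that act compactly on $H/HI$ and annihilate the kernel of this action. Every edge has infinite multiplicity, so $J(I)=I$. By \eqref{E:fibre}, the ideals of $\T$ therefore correspond to the open sets $O\subseteq Y\times\Omega$ with
\[
(\lambda_e\times\rho)^{-1}(O)\subseteq O\quad\text{for all }e.
\]
The sets $\pi^{-1}(U)\times\Omega$ qualify, because the $\lambda_e$ are descending. Conversely, the identity edges and the minimality of $\rho$ force $O=O'\times\Omega$. By (R2), each $y\in O'$ satisfies $y\in\pi^{-1}(U)\subseteq O'$ for some open $U$, so $O'$ is a preimage. By (R1), the ideal lattice of $\T$ is the lattice of open subsets of $X$. Hence $\T$ is tight over $X$, and $\T(U)$ is generated by $B'(U)$.

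\textit{$E$-theory.} By the universal property, $\T/\T(U)$ is the Toeplitz algebra of $H/HB'(U)$ over $B'/B'(U)$. The identity edges make this correspondence full, with faithful left action. By \cite[Theorem 4.4]{Pim97}, both $B'\to\T$ and $B'/B'(U)\to\T/\T(U)$ are $KK$-equivalences. So $B'(U)\to\T(U)$ is an $E$-equivalence by the five lemma. By Theorem \ref{T:quoted}(i), $B'\to\T$ is an $E(X)$-equivalence.

\textit{The diagonal.} For a word $\mu=(i,e_1,\dots,e_n)$ put $|\mu|=n$ and $M_\mu=p_iH_{e_1}\otimes\cdots\otimes H_{e_n}\subseteq\T$, with $M_\mu=p_iB'$ if $n=0$. The Fock representation gives a faithful representation of $\T$ on
\[
\bigoplus_{\mu,v}L(\mu,v),\qquad L(\mu,v)=M_\mu\otimes_{B'}\cH_v .
\]
By \eqref{E:fibre}, each $L(\mu,v)$ has dimension at most one. Let $D$ be the abelian algebra of elements of $\T$ that are diagonal for this decomposition. It contains every $p_iB'p_i$, and hence an approximate unit of $\T$. Let $\Psi$ be the compression to the diagonal, which is faithful.

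The \textit{monomials} $a=\xi\zeta^*$, with $\xi\in M_\mu$ and $\zeta\in M_\nu$, span a dense subspace of $\T$. Such an $a$ maps $L(\nu\tau,v)$ into $L(\mu\tau,v)$ for every string of edges $\tau$, and it kills all other summands. So $a$ normalizes $D$. It lies in $D$ if $\mu=\nu$, and $\Psi(a)=0$ otherwise. Thus $\Psi$ is a faithful conditional expectation of $\T$ onto $D$, and the monomials with $\mu\ne\nu$ span a dense subspace of its kernel.

If $\mu\neq\nu$ and $|\mu|=|\nu|$, then $a^2=0$. If $m=|\mu|-|\nu|\ne0$, choose a partition of unity $(f_l)$ on $\Omega$ with $f_l\,(f_l\circ\rho^{-m})=0$. Then $a=\sum_lf_la$, and each $f_la$ is a monomial of square zero by \eqref{E:comm}. Hence $D$ is a C*-diagonal.
\end{proof}

We can now answer Q2 and Q1.

\begin{thm}
\label{T:prim}
For a topological space $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $X$ is second countable, locally compact and sober;
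\item[(ii)] $X\cong\Prim A$ for a separable C*-algebra $A$;
\item[(iii)] $X\cong\Prim A$ for a separable nuclear C*-algebra $A$ with a C*-diagonal.
\end{itemize}
\end{thm}

\begin{proof}
Only (i) $\Rightarrow$ (iii) needs proof. Apply Theorem \ref{T:rich} with $B=0$, and then Proposition \ref{P:Toeplitz}.
\end{proof}

\begin{thm}
\label{T:main}
Let $A$ be a separable nuclear C*-algebra, and let $X=\Prim A$. The following are equivalent:
\begin{itemize}
\item[(i)] every ideal of $A$ satisfies the UCT;
\item[(ii)] $A$ is $E(X)$-equivalent to a continuous-trace algebra over $X$;
\item[(iii)] $A\otimes\cO_\infty\otimes\K$ has a C*-diagonal.
\end{itemize}
\end{thm}

\begin{proof}
(i) $\Rightarrow$ (ii). Take $B$ and $\phi$ from Theorem \ref{T:CT}. Both $B(U)$ and $A(U)$ are nuclear and satisfy the UCT, so $\phi$ is invertible on each $U$. Now apply Theorem \ref{T:quoted}(i).

(ii) $\Rightarrow$ (iii). Let $B$ be the continuous-trace algebra. Apply Theorem \ref{T:rich} to $SB$, and then Proposition \ref{P:Toeplitz}. We obtain a tight nuclear algebra $\T$ with a C*-diagonal that is $E(X)$-equivalent to $S^2B$, and hence to $A$. By Theorem \ref{T:quoted}(ii),
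\[
A\otimes\cO_\infty\otimes\K\cong\T\otimes\cO_\infty\otimes\K .
\]
Since $\cO_\infty\otimes\K$ has a C*-diagonal \cite{ES26a}, so does the right side.

(iii) $\Rightarrow$ (i). Write $A\otimes\cO_\infty\otimes\K=\ca_r(G,\Sigma)$ with $G$ principal. Nuclearity makes $G$ amenable \cite{Tak14}. So every ideal comes from an open invariant subset of $G^{(0)}$ \cite[Corollary 4.9]{Ren91}. Each ideal therefore has a Cartan subalgebra, and satisfies the UCT by \cite{BL17}. Finally, an ideal $I$ of $A$ is $KK$-equivalent to $I\otimes\cO_\infty\otimes\K$.
\end{proof}

\begin{cor}
For every separable nuclear C*-algebra $A$, the algebra $A\otimes\cO_2\otimes\K$ has a C*-diagonal.
\end{cor}

\begin{proof}
The ideals of $A\otimes\cO_2$ are $KK$-equivalent to $0$, and $\cO_2\otimes\cO_\infty\cong\cO_2$.
\end{proof}

\section{When do $k$-graph algebras have Cartan subalgebras}
\label{S:kgraph}

To apply Theorem \ref{T:main} to $\ca(\Lambda)$, we need the UCT for all of its ideals, including those that are not gauge invariant.

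\begin{prop}
\label{P:UCT}
Let $G$ be a second countable, amenable, Hausdorff \'etale groupoid. Suppose that there is a continuous cocycle $d:G\to\bZ^k$ which is injective on every isotropy group. Then every ideal of $\ca(G)$ satisfies the UCT.
\end{prop}

\begin{proof}
For nuclear algebras, the UCT passes to extensions, inductive limits and Morita equivalent algebras. So every ideal contains a maximal ideal among those satisfying the UCT, and it suffices to prove the following claim: every nonzero subquotient $Q$ of $\ca(G)$ has a nonzero hereditary subalgebra satisfying the UCT.

Call $H\le\bZ^k$ a \textit{period group} of $G$ if the set $N$ of isotropy elements with degree in $H$ is open, and $(s,d):N\to G^{(0)}\times H$ is onto. The trivial group is always a period group. Subgroups of $\bZ^k$ satisfy the ascending chain condition. So we may assume that $H$ is a period group of $G$, and that the claim holds for all groupoids having a strictly larger period group.

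The bundle $N\cong G^{(0)}\times H$ is clopen and normal, and $\rC(\widehat H)$ acts on $\ca(G)$ by central multipliers. By \cite{IKRSW21}, $\ca(G)=\ca(\G,\Sigma)$ for a twist over the amenable groupoid $\G=(G/N)\times\widehat H$. Here $\ca(N)$ corresponds to $\rC_0(\G^{(0)})$. Let $F\subseteq G^{(0)}\times\widehat H$ be the support of the action of this subalgebra on $Q$. Then $F$ is closed and invariant, and $Q$ is an ideal in a quotient of $\ca(\G|_F,\Sigma)$ into which $\rC_0(F)$ embeds.

Suppose that $\G|_F$ is effective. Then $\rC_0(F)$ is Cartan, so the quotient map is injective and $Q$ meets $\rC_0(F)$. Hence $Q$ contains the ideal of a nonempty open invariant subset of $F$. That ideal satisfies the UCT by \cite{BL17}.

Otherwise there are an open bisection $L\subseteq G$ of constant degree $m\notin H$ and an open set $V\subseteq\widehat H$ with the following property: the set $F\cap(s(L)\times V)$ is nonempty, and $L$ fixes the first coordinate of each of its points. Put $Q'=\rC_0(V)Q$. The support $F'$ of the action of $\rC_0(G^{(0)})$ on $Q'$ is the closure of the projection of $F\cap(G^{(0)}\times V)$. So $L$ fixes $W=F'\cap s(L)$ pointwise, and $H+\bZ m$ is a period group of $G|_W$. The algebra $\rC_0(W)Q'\rC_0(W)$ is a nonzero hereditary subalgebra of $Q$, and it is a subquotient of $\ca(G|_W)$. The induction hypothesis now proves the claim.
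\end{proof}

\begin{thm}
\label{T:kgraph}
For every $k$-graph $\Lambda$, the algebra $\ca(\Lambda)\otimes\cO_\infty\otimes\K$ has a C*-diagonal. In particular, if $\ca(\Lambda)$ is $\cO_\infty$-stable, then $\ca(\Lambda)\otimes\K$ has a C*-diagonal, whether or not $\M_\Lambda$ is Cartan.
\end{thm}

\begin{proof}
The path groupoid $\G_\Lambda$ is amenable and $\ca(\Lambda)\cong\ca(\G_\Lambda)$ \cite{KP00}. Apply Proposition \ref{P:UCT} to the cocycle $(x,m,y)\mapsto m$, and then Theorem \ref{T:main}.
\end{proof}

The factor $\cO_\infty$ cannot be omitted. Let $E$ be the $1$-graph with vertices $v$ and $w$, one loop at each vertex, and one edge with source $w$ and range $v$. Let $\Lambda_0$ be the $2$-graph obtained from $E\times E$ by deleting the vertex $(w,w)$ and all paths with that source. The obstruction below is the familiar fact that a normal Fredholm operator has index zero.

\begin{thm}
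\label{T:no}
No separable C*-algebra Morita equivalent to $\ca(\Lambda_0)$ has a Cartan subalgebra.
\end{thm}

\begin{proof}
Let $C=\ca(E)$, and let $I$ be the ideal generated by $s_w$. Then $I$ is essential and $C/I=\rC(\bT)$. Sending the loop at $w$ to $s_w$ maps $C$ onto the classical Toeplitz algebra $\T_1$, and maps $I$ onto the compacts. By \cite[Theorem 5.2]{RSY03},
\[
\ca(\Lambda_0)=(C\otimes C)/(I\otimes I).
\]
Let $J_1$ and $J_2$ be the images of $I\otimes C$ and $C\otimes I$. Then $J_1J_2=0$, and the image of $J_2$ is essential in $\ca(\Lambda_0)/J_1=\rC(\bT)\otimes C$. So $J_1$ is the annihilator of $J_2$. Applying a character of $C/I$ in the second variable gives a surjection $\ca(\Lambda_0)\to\T_1$. Its composition with the symbol map $\T_1\to\rC(\bT)$ kills $J_1$.

Let $A$ be Morita equivalent to $\ca(\Lambda_0)$. Keep the names $J_1,J_2$ for the corresponding ideals, and let $A\to T\to Q$ be the quotients corresponding to $\T_1$ and $\rC(\bT)$. Suppose that $A=\ca_r(G,\Sigma)$ has a Cartan subalgebra $D=\rC_0(G^{(0)})$, with expectation $\Psi$. The regular representations $\sigma_x$ at the units with trivial isotropy are irreducible and jointly faithful, and $\sigma_x(\Psi(a))$ is the diagonal part of $\sigma_x(a)$. Since $J_1$ is the annihilator of $J_2$,
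\[
J_1=\bigcap\{\ker\sigma_x:\sigma_x(J_2)\ne0\}.
\]
Let $b\in D$, let $f$ be a central multiplier of $A/J_1$, and let $a\in A$ lift $f\cdot(b+J_1)$. For each $\sigma_x$ in this intersection, $\sigma_x(a)$ is a scalar multiple of $\sigma_x(b)$, and so is diagonal. Hence $a-\Psi(a)\in J_1$. Thus the image of $D$ in $A/J_1$ is invariant under central multipliers. In particular, its image $\ol D$ in $Q$ is a $\rC(\bT)$-submodule. It is nonzero, because $D$ contains an approximate unit.

The algebra $Q$ has continuous trace, with spectrum $\bT$. Functional calculus on a nonzero positive element of $\ol D$ gives $p\in\ol D$ which is a projection of constant finite rank $r\ge1$ over some open arc $V$. The homomorphism $\rC_0(V)\to\ol D\subseteq Q$, $f\mapsto fp$, acts on $K_1\cong\bZ$ as multiplication by $\pm r$. So the unitization of $\ol D$ contains a unitary with nonzero class in $K_1(Q)$. Lift it to the unitization of $D$, and pass to the faithful irreducible representation of $T$. The result is a normal Fredholm operator. Its index is nonzero, because the index map of the Toeplitz extension is injective. This is a contradiction.
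\end{proof}

\begin{rem}
Stabilization is used in an essential way in Sections \ref{S:CT} and \ref{S:Y}, where the spectra have noncompact coordinates. Our argument does not decide whether a unital, separable, nuclear, $\cO_\infty$-stable C*-algebra whose ideals satisfy the UCT has a C*-diagonal before tensoring with $\K$. In the simple case it does, by \cite{ES26b}.
\end{rem}

\end{document}
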